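\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\km}{\mathcal{M}}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\MM}{\mathfrak{M}}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

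\title[K-equivalence and piecewise isomorphism]{K-equivalent varieties need not be piecewise isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension, we construct two birational smooth complex minimal models of general type which are not piecewise isomorphic. This answers a question of Yasuda and of Ivorra and Sebag in the negative. The examples come from a stably free module over a quaternion order, by means of an equivariant theorem on unimodular triangulations.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Batyrev and Kontsevich, it has been known that K-equivalent varieties have many invariants in common. Recall that two smooth projective varieties are \emph{K-equivalent} if they are birationally dominated by a third one on which their canonical divisors have the same pull-back. The basic examples are birational smooth minimal models, and crepant resolutions of one singular variety. Such varieties have the same Betti numbers and, by motivic integration, the same class in a completion of the localized Grothendieck ring of varieties, see \cite{Bat,DL}.

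The simplest geometric explanation would be that they are \emph{piecewise isomorphic}, that is, that they have finite partitions into locally closed subvarieties which are isomorphic in pairs. Yasuda asked whether this is always the case \cite[Problem 1.1]{Yas}, and constructed piecewise isomorphisms in the presence of suitable foliations. Ivorra and Sebag \cite{IS} took up the question and related it to conjectures on Chow motives. The answer is positive for ordinary flops. It is also positive for threefolds, which differ only by finitely many rational curves (compare \cite{LS,IS}). Neighbouring questions on cutting and pasting were answered in the negative by Borisov \cite{Bor} and by Lin and Shinder \cite{LinS}, but their examples do not decide this one.

\begin{thmintro}\label{thm:intro}
In every sufficiently large dimension, there is a normal projective complex variety $Y$ with ample canonical bundle which has two projective crepant resolutions $X_1$ and $X_2$ such that some subvariety of $X_2$ is not birational to any subvariety of $X_1$.

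In particular, $X_1$ and $X_2$ are K-equivalent smooth minimal models which are not piecewise isomorphic.
\end{thmintro}

We prove this as Theorem \ref{thm:main}. The piecewise isomorphisms which are excluded are arbitrary: they need not extend the given birational map, nor commute with the maps to $Y$.

Here is the mechanism. We arrange that one divisorial valuation has centers on $X_1$ and $X_2$ which are stably birational but not birational. They are fibered in tori $T_1$ and $T_2$ over a subvariety $B\subset Y$. The monodromy over $B$ is a generalized quaternion group $\Gamma$, and it moves all the other exceptional strata. No other part of $X_1$ can therefore make up for the difference between the two centers.

The tori are constructed in Section \ref{sec:tools}. The torus $T_2$ is rational, while $T_1$ comes from a stably free module of the kind discovered by Swan \cite{Swan}, and is irrational by a Noether--Fano argument. The main difficulty is to make both tori appear in \emph{smooth} crepant models of one singularity. This is done in Section \ref{sec:triang}. We use the method of Knudsen, Mumford and Waterman \cite{KKMS}, which lowers the indices of simplices by inserting lattice points in layers, and its developments for Cayley polytopes in \cite{HPPS,ALT,Liu}. The results of these papers do not apply directly, because we must preserve a group action and a prescribed simplex. Instead of dilating our polytopes, we add a common Minkowski summand to them. Section \ref{sec:global} passes from the toric model to projective varieties.

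\section{Arithmetic tools}\label{sec:tools}

\subsection{A stably free module}
Let $n\geq 2$ be a power of $2$ and let $\zeta\in\CC$ be a primitive $4n$-th root of unity. Inside Hamilton's quaternions, consider
$$\Gamma=\langle\zeta,\mathbf j\rangle,\qquad \ko=\ZZ[\zeta]\oplus\ZZ[\zeta]\mathbf j,\qquad D=\ko\otimes\QQ .$$
Set $r=4n$ and $J=\Gamma/\{\pm1\}$. The group $J$ has order $r$, and any set of representatives for it is a $\ZZ$-basis of $\ko$. The division algebra $D$ is a totally definite quaternion algebra over $F=\QQ(\zeta+\zeta^{-1})$. The field $F$ has degree $n$, discriminant $d_F=(2n)^n/2$, and a single prime above $2$. As $D$ splits at odd primes and $n$ is even, $D$ splits at all finite primes. All modules are left modules.

\begin{proposition}\label{prop:module}
If $n$ is large, there is an $\ko$-module $I$ such that $I\oplus\ko\simeq\ko^2$ and
\begin{equation}\label{eq:wide}
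\max_{\gamma\in\Gamma}|\langle u,\gamma w\rangle|\geq 4\qquad\text{for all nonzero } w\in I \text{ and } u\in\Hom_\ZZ(I,\ZZ).
\end{equation}
\end{proposition}

\begin{proof}
Choose a maximal order $\MM\supset\ko$. Eichler's formula says that the classes of left $\MM$-ideals, counted with certain weights at most $1$, have total mass $2\zeta_F(2)h_Fd_F^{3/2}(2\pi)^{-2n}$. All fibers of the reduced norm map to the narrow class group of $F$ have the same mass, see \cite{Vig} and \cite[\S5]{SV}. That group has order at most $2^nh_F$. Hence the set $S$ of classes in the trivial fiber satisfies
\begin{equation}\label{eq:mass}
|S|\geq d_F^{3/2}(8\pi^2)^{-n}\geq \tfrac13\,(2n)^{3n/2}(8\pi^2)^{-n}.
\end{equation}

Call $\beta\in\ko\setminus\{0\}$ \emph{small} if its $r$ coordinates lie in $[-3,3]$. In this case $\nrd\beta$ is totally positive of trace at most $36n^2$, so that $N_{F/\QQ}(\nrd\beta)\leq(36n)^n$. Let us count the left ideals of $\MM$ containing $\beta$. Consider a prime $\mathfrak p$ of norm $q$, where $\beta$ has elementary divisors $\mathfrak p^a,\mathfrak p^b$ with $a\leq b$. The local ideals containing $\beta$ correspond to the submodules of $\ko_F/\mathfrak p^a\oplus\ko_F/\mathfrak p^b$. By Hermite normal form, there are at most $(b+1)(1+q+\dots+q^a)$ of them. This is at most $q^{a+b}$ if $q\geq3$, and at most $2q^{a+b}$ if $q=2$. So at most $2\cdot7^{4n}(36n)^n$ left ideals of $\MM$ contain a small element. By \eqref{eq:mass}, for large $n$ some class in $S$ contains none of these ideals.

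Denote finite adelic completions by hats. Totally positive elements of $F$ are reduced norms, and $\nrd(\widehat\MM^\times)=\widehat\ko_F^\times$. Our class is therefore represented by $D\cap\widehat\MM\alpha$ for some $\alpha\in\widehat D^\times$ with $\nrd\alpha=1$. Set $I=D\cap\widehat\ko\alpha$. Strong approximation for $\mathrm{SL}_2(D)$ gives $\mathrm{diag}(\alpha,1)\in\mathrm{GL}_2(\widehat\ko)\,\mathrm{SL}_2(D)$, whence $I\oplus\ko\simeq\ko^2$.

Finally, for $u\neq0$ the map $w\mapsto\sum_{\gamma\in\Gamma/\pm1}\langle u,\gamma^{-1}w\rangle\gamma$ is a nonzero $\ko$-linear map $I\to\ko$. It is thus right multiplication by some $\delta\in D^\times$. If \eqref{eq:wide} failed for $u$ and $w$, the ideal $\MM I\delta\subset\MM$ would contain the small element $w\delta$, contrary to the choice of the class.
\end{proof}

We fix such $n$ and $I$ from now on, and set $\Lambda=\ko^2$.

\begin{lemma}\label{lem:vectors}
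There are $e_1,e_2\in\Lambda$, each generating a free direct summand, such that $\Lambda/\ko e_1\simeq I$, $\Lambda/\ko e_2\simeq\ko$ and $e_1\equiv e_2\bmod 2\Lambda$.
\end{lemma}

\begin{proof}
Take $e_2=(1,0)$, and obtain $e_1$ from Proposition \ref{prop:module}. The ring $\ko/2\ko=\mathbb F_2[J]$ is local, since $J$ is a $2$-group. Hence one coordinate of $e_1$ is a unit modulo $2$, and a product of elementary matrices moves $e_1$ to $(1,0)$ modulo $2$. These matrices lift to $\ko$.
\end{proof}

\subsection{An irrational torus}
Let $T$ be a torus with character lattice $M$ over an algebraically closed field of characteristic zero, and let $\omega=\bigwedge_i dx_i/x_i$ be its invariant volume form. For a prime divisor $E$ on a smooth birational model of $T$, set $a(E)=1+\ord_E\omega$. The next lemma is an instance of the relation between Frobenius splitting and log canonicity \cite{HW}.

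\begin{lemma}\label{lem:cartier}
Let $f$ be a Laurent polynomial whose Newton polytope $P$ has $0$ as a vertex. Let $\lambda>0$ be such that $\lambda'P\cap M=\{0\}$ for $0\leq\lambda'<\lambda$. Then $a(E)\geq0$ and $a(E)\geq\lambda\ord_Ef$ for every $E$.
\end{lemma}

\begin{proof}
Spread out and reduce to a finite field of large characteristic $p$, so that $a(E)$ and $\ord_Ef$ are unchanged and the constant term of $f$ stays nonzero. The Cartier operator $\mathcal C$ sends $\chi^u\omega$ to $\chi^{u/p}\omega$ if $u\in pM$, and to $0$ otherwise. For an integer $0\leq b<\lambda p$, the only exponent of $f^b$ in $pM$ is $0$. So $\mathcal C(f^b\omega)$ is a nonzero constant multiple of $\omega$. On the other hand, the formula for $\mathcal C$ in local coordinates along $E$ gives $1+\ord_E\mathcal C(\eta)\geq(1+\ord_E\eta)/p$ for every rational top form $\eta$. Thus $(p-1)a(E)\geq b\ord_Ef$. Take $b=0$ for the first claim. For the second, let $p\to\infty$ with $b/p\to\lambda$.
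\end{proof}

\begin{proposition}\label{prop:tori}
Let $K'/K$ be a Galois extension of fields of characteristic zero with group $\Gamma$. Let $T_i$ be the $K$-torus split by $K'$ with cocharacter lattice $\Lambda/\ko e_i$. Then $T_2$ is $K$-rational and $T_1$ is not.
\end{proposition}

\begin{proof}
The lattice $\ko$ is induced from the sign character of $\{\pm1\}$. Hence $T_2$ is a Weil restriction of a one-dimensional torus, and is rational.

Suppose that there is a birational map $T_1\dashrightarrow\PP^r$ over $K$. Over $\overline K$, write it as $(f_0:\dots:f_r)$, where the $f_i$ are Laurent polynomials without common factor. Let $P_0$ be the convex hull of all their exponents, and write $P_0=b+P$, where $b$ is the barycenter. The tuple $(f_i)$ is unique up to a unit. Hence $P$ is $\Gamma$-invariant, and in particular $P=-P$. Since $I\otimes\QQ$ is irreducible, $P$ has full dimension. So $\|w\|=\max_{u\in P}\langle u,w\rangle$ is an invariant norm on $I\otimes\RR$. Let $\mu$ be its minimum on $I\setminus\{0\}$.

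Apply \eqref{eq:wide} to a shortest vector $w$. If $\lambda'(P-P)$ contains a nonzero character, we get $2\lambda'\mu\geq4$. Taking $\lambda'=1$ shows that $t:=1/\mu\leq1/2$. Moreover, Lemma \ref{lem:cartier} applies with $\lambda=2t$ to $\chi^{-u_0}f$, where $f$ is a general linear combination of the $f_i$ and $u_0$ is any vertex of $P_0$.

For a prime divisor $E\subset\PP^r_{\overline K}$, define $w_E\in I$ by $\ord_E\chi^u=\langle u,w_E\rangle$, and put
$$m_E=\min_i\ord_Ef_i-\langle b,w_E\rangle .$$
Choosing $u_0$ to minimize $\langle\,\cdot\,,w_E\rangle$, we obtain $a(E)\geq2t(m_E+\|w_E\|)$. Therefore
$$a(E)-1-tm_E\ \geq\ \tfrac12a(E)-1+t\|w_E\|.$$
We claim that the left hand side is nonnegative. If $w_E\neq0$, this follows from $t\|w_E\|\geq1$. If $w_E=0$, then $E$ has a center on the torus and $a(E)$ is its usual log discrepancy. Either $a(E)\geq2$ and the claim follows, or the center is a divisor. In the latter case $a(E)=1$, and $m_E=0$ because the $f_i$ have no common factor.

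Now multiply by $\deg E$ and sum over all $E$. The divisor $\sum(a(E)-1)E$ is canonical. The divisor $\sum m_EE$ has degree $-1$, since principal divisors have degree zero and $\mathrm{div}(f_0)-\sum_E(\min_i\ord_Ef_i)E$ is a hyperplane. We get $0\leq-(r+1)+t$, which is absurd.
\end{proof}

\begin{remark}
Since $T_1\times T_2\simeq T_2\times T_2$, the torus $T_1$ is stably rational. So it does not satisfy Voskresenski\u\i's conjecture \cite{Vos} that stably rational tori are rational. For us it is only a tool. What matters below is the particular way in which its lattice is presented in Lemma \ref{lem:vectors}.
\end{remark}

\section{Equivariant unimodular triangulations}\label{sec:triang}

\subsection{Definitions and main statement}
Set $V=\Lambda\otimes\RR$. The group $\Gamma$ acts freely on $V\setminus\{0\}$, because $\gamma-1\in D^\times$ for $\gamma\neq1$. We write $z$ for $-1\in\Gamma$, and we call the elements of $J$ \emph{colours}. If $j$ is the class of $\gamma$, set $\Lambda_j=\frac12\gamma e_i+\Lambda$. By Lemma \ref{lem:vectors}, these cosets do not depend on $i$, and they are distinct elements of order two in $V/\Lambda$. Points of $\Lambda_j$ are said to have colour $j$. Consider the $\Gamma$-lattice of rank $3r$
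$$N=\Big\{(t,v)\in\ZZ^J\times V\ \Big|\ v+\Lambda=\sum_jt_j\Lambda_j\text{ in }V/\Lambda\Big\}.$$
For $a\in\Lambda_j$, put $\hat a=(\varepsilon_j,a)\in N$, where $(\varepsilon_j)$ is the standard basis of $\ZZ^J$. The orbit $\sigma_i=\frac12\Gamma e_i$ has two opposite points of each colour.

\begin{theorem}\label{thm:toric}
There are a strictly convex $\Gamma$-invariant cone of full dimension in $N\otimes\RR$, and two smooth projective $\Gamma$-invariant subdivisions $\Sigma_1,\Sigma_2$ of it, with the following properties.
\begin{enumerate}
\item All ray generators of $\Sigma_i$ lie on the hyperplane $\sum t_j=1$.
\item The set $\hat\sigma_i$ spans a cone of $\Sigma_i$, and this is the only nonzero $\Gamma$-stable cone of $\Sigma_i$.
\item The quotient $N/\ZZ\hat\sigma_i$ is isomorphic to $\Lambda/\ko e_i$.
\end{enumerate}
\end{theorem}

We describe subdivisions by height functions, as in \cite{DRS}. A \emph{configuration} is a nonempty finite $\Gamma$-set $A$, with an equivariant map to $\bigsqcup_j\Lambda_j$ and an invariant function $h\colon A\to\RR$. We write $A_j$ for the part of colour $j$, and use the same notation for subsets of $A$. For $u\in V^*$, let $A(u)$ consist of the points which minimize $h-u$ within their own colour. The sets $A(u)$ are the \emph{cells}. The cones spanned by the $\hat a$ in a cell, together with their faces, form the regular subdivision defined by $h$.

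A cell $\rho$ is \emph{simplicial} if the vectors $\hat a$, $a\in\rho$, are linearly independent. Let $L(\rho)\subset\Lambda$ be generated by the differences of points of $\rho$ of equal colour. Since $\rho$ meets every colour,
\begin{equation}\label{eq:quot}
N/\ZZ\hat\rho\simeq\Lambda/L(\rho).
\end{equation}
We denote the torsion subgroup of \eqref{eq:quot} by $G(\rho)$, and call its order the \emph{index} of $\rho$.

To \emph{refine by} an invariant function $h'$ means to replace $h$ by $h+\epsilon h'$ with $\epsilon>0$ small. Every new cell is obtained from an old cell $\rho$ and some $u\in V^*$ by keeping, in each colour, the points of $\rho$ which minimize $h'-u$ (see \cite[\S2.3]{DRS}). The new $A(0)$ is obtained from the old one by taking $u=0$.

In the rest of this section, $(e,\sigma)$ stands for either $(e_1,\sigma_1)$ or $(e_2,\sigma_2)$.

\begin{definition}
A configuration is \emph{adapted} to $\sigma$ if all its cells are simplicial, if $A(0)$ maps bijectively onto $\sigma$, and if every cell containing two distinct points of one $\Gamma$-orbit has index $1$.
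\end{definition}

In an adapted configuration we discard the points which lie in no cell. This does not change the polytopes $\conv A_j$, and it makes $A$ a subset of $V$. Note that
\begin{equation}\label{eq:opposite}
\text{if a cell contains both $a$ and $-a$, then $a\in\sigma$.}
\end{equation}
Indeed, if the cell is $A(u)$, then $u(a)=0$ and $h(a)\leq h(b)\pm u(b)$ for all $b$ of the same colour as $a$. Thus $a\in A(0)$.

We will use the following form of the staircase triangulation of a cube.

\begin{lemma}\label{lem:cube}
Let $\ell$ be an affine function on $\RR^p$ whose linear coefficients are all $\pm1$, and let $u$ be linear. The points of $\{0,1\}^p$ minimizing $-\ell^2-u$ are affinely independent, and their differences generate a saturated sublattice of $\ZZ^p$.
\end{lemma}

\begin{proof}
Reflecting coordinates, we may assume that all the coefficients are $1$. Replacing two incomparable points by their coordinatewise minimum and maximum strictly lowers the sum of the two values. So the minimizers form a chain.
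\end{proof}

\subsection{A first triangulation}
Fix a $\Gamma$-invariant Euclidean norm on $V$.

\begin{proposition}\label{prop:start}
For all large $R$, the set $A$ of points of $\bigsqcup_j\Lambda_j$ of norm at most $R$ has a height function which makes it adapted to $\sigma$.
\end{proposition}

\begin{proof}
Write $\Lambda=\ko e\oplus I'$ as $\ko$-modules. Let $s_j$ be the coordinates on the first summand in a basis $(\gamma_je)_{j\in J}$, where $\gamma_j$ represents $j$. On $\Lambda_g$, the coordinate $s_g$ lies in $\frac12+\ZZ$ and the other $s_j$ are integers. Choose a smooth projective $\Gamma$-invariant fan for $I'$ \cite{CHS}, and an invariant strictly convex support function $\psi$ for it. For each ray $\tau$, let $x_\tau$ be the piecewise linear function which is $1$ on the generator of $\tau$ and $0$ on the other rays. For a large constant $C$, the function
$$\Phi=C\psi+\sum_\tau x_\tau^2+\sum_js_j^2$$
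is strictly convex on the unit ball of $V$. We start with
$$h=R^2\Phi(\,\cdot\,/R)=CR\psi+\sum x_\tau^2+\sum s_j^2 .$$
Since $\psi\geq0$, we have $A(0)=\sigma$. No refinement changes this, as $\sigma$ is a single orbit.

The cells have diameter $o(R)$, uniformly as $R\to\infty$. To see this, take any sequence of pairs $(R,u)$ with $R\to\infty$. Along a subsequence, $(\Phi-u/R)/(1+|u|/R)$ converges uniformly on the unit ball, either to a strictly convex function or to a nonzero linear one. The limit has a unique minimizer. Each $A_j/R$ becomes dense in the ball, so all points of $A(u)/R$ converge to that minimizer.

Call a cell \emph{inner} if it lies in the ball of radius $R/2$. Since $\gamma-1$ is invertible for $\gamma\neq1$, every cell containing two points of one orbit is inner when $R$ is large.

Let us describe an inner cell $A(u)$. In $CR\psi+\sum x_\tau^2$, replace each square by the piecewise linear interpolation of its values at the integers. If $C$ is large, independently of $R$, the result is convex on the projection of the ball of radius $R$. Its maximal domains of linearity are the unit cubes in the maximal cones. Local minima of a convex function are global. Hence the $I'$-components of the points of each colour in $A(u)$ form the vertex set of one and the same face of such a cube. Each $s_j$ separately minimizes a quadratic function on $\ZZ$ or $\frac12+\ZZ$. So each colour of the cell is the vertex set of a unit cube in the coordinates $s_j,x_\tau$. If a coordinate is nonconstant on two colours, it takes the same two integer values on both.

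Refine by the function equal to $\sum c_{g,\tau}x_\tau^2+\sum c_{g,j}s_j^2$ in colour $g$. Here the coefficients are invariant, and $c_{g,\tau}\neq c_{g',\tau}$, $c_{g,j}\neq c_{g',j}$ for $g\neq g'$. This is possible because $\Gamma$ acts freely on the rays and $J$ acts freely on itself. A coordinate with values $p,p+1\in\ZZ$ stays nonconstant in colour $g$ only if $2p+1$ times its coefficient equals the corresponding coefficient of the linear function. After this refinement, each coordinate is therefore nonconstant in at most one colour.

Next choose an odd function $\ell=\sum\pm x_\tau+\sum s_j$, and refine by the function equal to $-(\ell\circ\gamma_g^{-1})^2$ in colour $g$. This function is invariant. By Lemma \ref{lem:cube}, all cells obtained from inner cells are now simplicial of index $1$. The remaining cells contain no two points of one orbit. A last refinement by a generic invariant function makes them simplicial.
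\end{proof}

\subsection{Lowering the index}
Let $A$ be an adapted configuration. A \emph{box point} is a nonzero vector $m\in[0,1)^A$, supported in a cell, such that $\sum m_a\hat a\in N$. For a cell $\rho$, put
$$N_\rho=\Big\{x\in\RR^\rho\ \Big|\ \sum x_a\hat a\in N\Big\}.$$
Then $G(\rho)=N_\rho/\ZZ^\rho$, and the box points supported in $\rho$ represent its nonzero elements.

A $\Gamma$-stable set of box points is \emph{admissible} if no cell supports two of its members. A cell supporting a box point has index greater than $1$, so it contains no two points of one orbit. Consequently $\Gamma$ acts freely on box points, and every orbit is admissible.

\begin{definition}
Let $\nu\geq2$. An adapted configuration has \emph{complexity at most $(\nu,s)$} if all its indices are at most $\nu$, and there are admissible sets $\km_1,\dots,\km_s$ such that every cell of index $\nu$ supports a member of one of them.
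\end{definition}

\begin{proposition}\label{prop:round}
Let $A$ be adapted to $\sigma$, and set $k=4r$. There is a configuration $A'$ adapted to $\sigma$ such that
\begin{equation}\label{eq:hull}
\conv A'_g=\conv A_g+k\sum_{j\in J}\conv A_j\qquad(g\in J),
\end{equation}
with the following property. If $A$ has complexity at most $(\nu,s)$, for given $\nu\geq2$ and $s\geq1$, then $A'$ has complexity at most $(\nu,s-1)$. If all cells of $A$ have index $1$, then so do all cells of $A'$.
\end{proposition}

\begin{proof}
Put $\km=\km_1$ in the first case and $\km=\emptyset$ in the second.

\smallskip\noindent\emph{Step 1. The new points.}
A \emph{layer} is a symbol $\lambda=(g,p)$, where $g\in J$ and $p$ is $0$, $m$ or $2m$ for some $m\in\km$. Its \emph{level} is $0$, $1$ or $2$ accordingly. The points of this layer are the vectors $x\in p+\ZZ_{\geq0}^A$ which are supported in a cell and satisfy
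\begin{equation}\label{eq:sums}
\sum_{a\in A_j}x_a=k+\delta_{gj}\qquad(j\in J).
\end{equation}
Let $A'$ be the disjoint union of the layers, and map $x$ to $\sum x_aa$. This point lies in $\Lambda_g$ because $k$ is even. A cell has at most $2r+1$ points of each colour. So the sums $\sum_{a\in A_j}m_a$ are integers which are at most $k/2$, and there is room for the levels $1$ and $2$ in \eqref{eq:sums}. All points of $A'_g$ lie in the right hand side of \eqref{eq:hull}, and its vertices occur in level $0$. This proves \eqref{eq:hull}.

We start from the height function $h_1(x)=\sum x_ah(a)$. Its cells are the sets
$$\tilde\rho=\{x\in A'\mid\supp x\subset\rho\},$$
where $\rho$ is a cell of $A$. We will refine seven times. A cell obtained from $\tilde\rho$ is said to lie \emph{over} $\rho$.

We use the following elementary fact. Suppose that a sum of convex functions of single coordinates is minimized over the integer points of a box with prescribed coordinate sum. Then there is a multiplier $\mu$ such that the minimizers are exactly the points at which each coordinate $x_a$ minimizes its own function minus $\mu x_a$. In particular, the minimizers are again the points of a box with that coordinate sum.

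\smallskip\noindent\emph{Step 2. Cells of width less than one.}
For every $m\in\km$, choose a point $w\in\supp m$ and pairwise distinct positive numbers $\theta_g$, $g\in J$. Make these choices equivariantly. Let $j_0$ be the colour of $w$, and let $c=\sum_{a\in A_{j_0}}m_a$. Since $c$ is a positive integer, $\supp m$ has a point of colour $j_0$ other than $w$. On the layers $(g,m)$ and $(g,2m)$, put
$$y=\sum_{a\in A_{j_0}\setminus\{w\}}(x_a-m_a)=n_g+m_w-x_w,\qquad\text{where } n_g=k+\delta_{gj_0}-c\geq c .$$
Thus $y\in[0,n_g]$, and $y$ is an integer in level $1$ but not in level $2$. Set $\varphi(y)=\sum_{i\geq c}\max(0,y-i)$, the sum being over integers. Refine successively by
$$h_2=-\theta_g\ \text{ in levels }1,2;\qquad h_3=\varphi(y)\ \text{ in levels }1,2;\qquad h_4=-\theta_g\ \text{ in level }2,$$
each function being zero in the other levels.

Let $\tau$ be a resulting cell over $\rho$. By the fact recalled above, its part in each layer is defined by bounds on single coordinates. If $\rho$ supports no member of $\km$, then $\tau$ has only level $0$, and is of the form $\tilde\rho'$ with $\rho'\subset\rho$. If $\rho$ supports $m\in\km$, we claim the following.

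\begin{itemize}
\item[$(*)$] There is $a\in\supp m$ such that $x_a$ is constant on each layer of $\tau$. At most one colour of $\tau$ meets more than one layer. Such a colour meets exactly two, and the two values of $x_a$ differ by a number $\delta$ with $0<\delta<1$.
\end{itemize}

Once $(*)$ holds, it persists under refinement.

Consider first $h_2$. By \eqref{eq:sums}, up to a constant in each colour, we may write $-u=\sum v_ax_a$ with $\min_{a\in\rho_j}v_a=0$ for all $j$. Put $\Theta=\sum v_am_a$. The minima of $h_2-u$ in the three levels of colour $g$ are $0$, $\Theta-\theta_g$ and $2\Theta-\theta_g$. If $\Theta>0$, then $(*)$ holds for any $a\in\supp m$ with $v_a>0$, and $\delta=m_a$. If $\Theta=0$, replace $\rho$ by $\{a\mid v_a=0\}$, which contains $\supp m$. The cell then consists of all points of $\tilde\rho$ of levels $1$ and $2$.

We continue with this last case. In the next two refinements, we write the linear function, up to a constant in each colour, as
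$$-u=ty+\sum_{a\neq w}v_a(x_a-m_a),\qquad\min_{a\in\rho_j\setminus\{w\}}v_a=0\quad\text{for all } j.$$
After refining by $h_3$, the cell is given by $x_a=m_a$ whenever $v_a>0$, and by $y\in I_g$, where $I_g$ is the set of minimizers of $\varphi(y)+ty$ on $[0,n_g]$. Suppose that $v_a>0$ for some $a\in\supp m\setminus\{w\}$, or that all the $I_g$ are points. Then only level $1$ remains, and $(*)$ holds for $a$ or for $w$ respectively.

Otherwise, remove from $\rho$ the points with $v_a>0$. Now $\varphi(y)+ty$ is constant on an interval $[b_0,b]$, which is either $[0,c]$ or $[b-1,b]$ with $b>c$. Call $g$ \emph{active} if $n_g\geq b$. An inactive colour has only level $1$, with $y=n_g$. An active colour has $I_g=[b_0,b]$ and has points of level $2$, all of them with $y=b-m_w$.

Finally consider $h_4$, with new coefficients $t$ and $v_a$. In an active colour $g$, the minimum in level $2$ minus the minimum in level $1$ equals $\Theta'-\theta_g$, where
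$$\Theta'=\sum_{a\neq w}v_am_a+t(b-m_w)-\min(tb_0,tb)\geq0$$
does not depend on $g$. So at most one colour keeps both levels. The following cases are exhaustive.
\begin{itemize}
\item If $\Theta'=0$, the active colours keep only level $2$. Take $a=w$.
\item If $v_a>0$ for some $a\in\supp m\setminus\{w\}$, take this $a$. Then $\delta=m_a$.
\item If $t<0$, then $y=b$ in level $1$ of the active colours. Take $a=w$, so that $\delta=m_w$.
\item If $t>0$ and $b>c$, then $y=b-1$ there. Take $a=w$, so that $\delta=1-m_w$.
\item If $t>0$ and $b=c$, all colours are active. We have $y=0$ in level $1$ and $y=c-m_w$ in level $2$. Take $a\in\supp m\setminus\{w\}$ of colour $j_0$. Then $x_a$ equals $m_a$ and $2m_a$ respectively, and $\delta=m_a$.
\end{itemize}
This proves $(*)$.

\smallskip\noindent\emph{Step 3. Triangulating the layers.}
We now refine further, so that every cell $\tau$ over $\rho$ has the following property.

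\begin{itemize}
\item[$(**)$] Choose a base point in each layer of $\tau$, and subtract it from the other points of that layer. All these differences together form a basis of a saturated sublattice of $\ZZ^\rho$.
\end{itemize}

For $x$ in the layer $\lambda=(g,p)$ and $[a]\in A/\{\pm1\}$, define the integer $\bar x_{[a]}=(x-p)_a+(x-p)_{-a}$. By \eqref{eq:opposite}, passing from $x$ to $\bar x$ loses information on $\tilde\rho$ only if $\rho$ contains two opposite points of $\sigma$. In that case $\rho$ has index $1$, so the cells produced by Step 2 are of the form $\tilde\rho'$. Refine by
$$h_5=\sum_{[a]}c_{\lambda,[a]}\,\bar x_{[a]}^2 .$$
Here the coefficients are positive and invariant, and their values on the distinct orbits of pairs $(\lambda,[a])$ are linearly independent over $\QQ$.

Let $\tau$ be a resulting cell over $\rho$, and fix a colour $j$. On each layer $\lambda$ of $\tau$, a coordinate $\bar x_{[a]}$ with $a\in\rho_j$ takes either one value or two consecutive values $i,i+1$. In the second case, we join $\lambda$ to $[a]$ by an edge, and we have
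$$u_{[a]}+\mu_\lambda=(2i+1)\,c_{\lambda,[a]} .$$
Here $\mu_\lambda$ is the multiplier of the layer, and $u_{[a]}$ does not depend on the layer: it is $u(a)$, or $\max(u(a),u(-a))$ if both points are available.

The pairs $(\lambda,[a])$ which occur lie in distinct orbits. Indeed, only $1$ and $z$ preserve $j$. The element $z$ fixes $[a]$, and it either fixes $\lambda$ or sends it to a layer which does not meet $\tilde\rho$. An alternating sum along a cycle would thus contradict linear independence, so our graph is a forest.

It follows that the vectors $\bar x$ in one layer of $\tau$ are, up to translation, the vertices of a product of hypersimplices. Moreover, the difference lattices of these products are independent, and their sum is saturated, since it has a basis consisting of the edge vectors of a forest.

A product of hypersimplices has width one with respect to each of its facets. Hence all its pulling triangulations are unimodular \cite[\S2]{HPPS}. Distinct pairs $(\lambda,\bar x)$ with the same $\lambda$ lie in distinct orbits. Number the orbits of such pairs, and refine by the function $h_6$ equal to $-\eta^i$ on the $i$-th orbit, with $\eta>0$ small. This induces a pulling triangulation in each layer. Thus $(**)$ now holds for the vectors $\bar x$ in place of $x$.

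It remains to treat the fibers of $x\mapsto(\lambda,\bar x)$ on a cell $\tau$. Write $\pm a_j$ for the points of $\sigma$ of colour $j$. The functions $h_5$ and $h_6$ factor through $(\lambda,\bar x)$. So there is a set $J_0\subset J$, depending only on $\tau$, such that each fiber consists of all ways of distributing $\bar x_{[a_j]}$ between $a_j$ and $-a_j$ for $j\in J_0$. We may assume that $J_0\neq\emptyset$, so that only level $0$ occurs. Label the fibers by $\kappa=(\lambda,x|_{A\setminus\sigma})$, and refine by
$$h_7=\sum_{a\in\sigma}c'_{\kappa,a}\,x_a^2,$$
with coefficients chosen in the same way as for $h_5$. Each surviving fiber becomes a unit cube. If the direction $j$ occurs in the cube labelled $\kappa$, then
\begin{equation}\label{eq:slope}
2u(a_j)=(2i+1)\,c'_{\kappa,a_j}-(2i'+1)\,c'_{\kappa,-a_j},\qquad i+i'+1=\bar x_{[a_j]},
\end{equation}
for some integers $i,i'\geq0$.

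Suppose that this happens for two labels $\kappa\neq\kappa'$ of $\tau$. By \eqref{eq:opposite}, we have $\kappa'\neq z\kappa$. So the two right hand sides involve disjoint sets of orbits, and both must vanish. Vanishing for $\kappa$ forces $z\kappa=\kappa$ and $i=i'$. Then $x|_{A\setminus\sigma}=0$ by \eqref{eq:opposite}. Hence the odd number $\bar x_{[a_j]}$ equals $k+\delta_{gj}$, and $g=j$. This determines $\kappa$. The same argument applies to $\kappa'$, a contradiction.

So each direction occurs in at most one cube. Put $\ell=\sum_j(x_{a_j}-x_{-a_j})$, and refine by the invariant function $h_8$ equal to $-(\ell\circ\gamma_g^{-1})^2$ in colour $g$, where $\gamma_g$ represents $g$. By Lemma \ref{lem:cube}, the differences within the fibers form a basis of a saturated sublattice of the kernel of $x\mapsto\bar x$. Together with the statement for the vectors $\bar x$, this gives $(**)$.

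\smallskip\noindent\emph{Step 4. Indices.}
Let $\tau$ be a final cell over $\rho$. By $(*)$ and $(**)$ it is simplicial. We can view $L(\tau)$ as a sublattice of $N_\rho$, and then $G(\tau)$ is the torsion subgroup of $N_\rho/L(\tau)$.

Suppose that every colour of $\tau$ meets a single layer. Then $L(\tau)$ is saturated in $\ZZ^\rho$, so $G(\tau)$ embeds in $G(\rho)$. If $\rho$ supports $m\in\km$, the image does not contain $m$, because the coordinate $x_a$ of $(*)$ vanishes on $L(\tau)$.

Suppose instead that one colour meets two layers, and let $\xi$ be the difference of their base points. Then $L(\tau)$ is saturated in $\ZZ^{\rho\setminus\{a\}}\oplus\ZZ\xi$, and this lattice has index $\delta\,|G(\rho)|$ in $N_\rho$.

In all cases $|G(\tau)|\leq|G(\rho)|$, with strict inequality if $\rho$ supports a member of $\km$.

Let us check that $A'$ is adapted. If $\tau$ contains $x$ and $\gamma x$ with $\gamma\neq1$, then $\rho$ contains two points of one orbit. So $\rho$ has index $1$, and therefore $\tau$ has index $1$. The cell $A'(0)$ is obtained from $\tilde\sigma$, on which $h_2,\dots,h_6$ are constant in each colour. In colour $g$, minimizing $h_7$ forces $x_{a_j}=x_{-a_j}$ for $j\neq g$, and $x_{a_g}-x_{-a_g}=\pm1$. These two points map to $\pm a_g$, and both survive $h_8$. So $A'(0)$ maps bijectively onto $\sigma$.

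It remains to bound the complexity. Let $\beta$ be a box point of $A'$ supported in level $0$ of a cell $\tau$ over $\rho$. The vector $\sum_x\beta_xx$ lies in $N_\rho$. Let $\pi(\beta)$ be its coordinatewise fractional part. The map $\pi$ is equivariant and does not depend on $\tau$ or $\rho$. The coefficients of $\beta$ have integral sum in each colour. By $(**)$, it follows that $\pi$ sends the box points supported in level $0$ of $\tau$ injectively to box points supported in $\rho$. Hence the sets $\pi^{-1}(\km_i)$, $2\leq i\leq s$, are admissible.

If $\tau$ has index $\nu$, then $\rho$ has index $\nu$ and supports no member of $\km_1$. So $\rho$ supports a member of some $\km_i$ with $i\geq2$. Moreover $\tau$ lies in level $0$, and $\pi$ is a bijection between the box points of $\tau$ and those of $\rho$. Thus $\tau$ supports a member of $\pi^{-1}(\km_i)$, as required.
\end{proof}

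\begin{proof}[Proof of Theorem \ref{thm:toric}]
Apply Proposition \ref{prop:start} to $\sigma_1$ and to $\sigma_2$, with the same $R$. An adapted configuration with maximal index $\nu\geq2$ has complexity at most $(\nu,s)$, where $s$ is the number of orbits of box points. Complexity at most $(\nu,0)$ means that all indices are less than $\nu$. So finitely many applications of Proposition \ref{prop:round} make all indices equal to $1$, and further applications preserve this.

Apply it the same number of times to both configurations. By \eqref{eq:hull}, the two results have the same polytopes $\conv A_j$. Hence the vectors $\hat a$ span the same cone in both cases. We obtain smooth invariant subdivisions $\Sigma_1,\Sigma_2$ of this cone which satisfy (1). They are projective, as the heights can be made rational by a small invariant perturbation.

The space of invariants in $N\otimes\RR$ is the line through $(1,\dots,1;0)$, and this vector is in the relative interior of the cone on $\hat\sigma_i$. The sum of the generators of a nonzero stable cone is an invariant vector in its relative interior. This proves (2). Finally, (3) is \eqref{eq:quot}, since $L(\sigma_i)=\ko e_i$.
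\end{proof}

\section{From toric models to minimal models}\label{sec:global}

\subsection{The construction}
We work over $\CC$ and set $d=3r$. Theorem \ref{thm:toric} gives an affine Gorenstein toric variety $U$ of dimension $d$ with a $\Gamma$-action, and two equivariant projective crepant resolutions $U_i\to U$. Let $o\in U$ be the torus fixed point. The polytopes $\conv A_j$ are symmetric and of full dimension. So the invariant vector $(2,\dots,2;0)\in N$ is interior to the cone. It defines a $\Gm$-action which commutes with $\Gamma$ and contracts $U$ to $o$.

We globalize by a variant of the Godeaux--Serre construction \cite{Serre}. Fix any integer $q\geq2d$, and put
$$E=\CC[\Gamma]^{\oplus(q+1)},\qquad H=\Gm\times\Gamma,\qquad Q=\big((U\times E)\setminus\{(o,0)\}\big)/H,$$
where $\Gm$ acts on $E$ by scalars. Then $Q$ is a normal projective variety. Let $E^\circ\subset E$ be the open set of vectors spanning a line with trivial stabilizer in $\Gamma$. The group $H$ acts freely on $E^\circ$, and the complement of $Q^\circ=(U\times E^\circ)/H$ in $Q$ has codimension greater than $q$. The maps
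$$Q_i^\circ=(U_i\times E^\circ)/H\longrightarrow Q^\circ$$
are projective crepant resolutions. The canonical bundle of $Q^\circ$ is associated with a character of $H$, so a power of it extends to a line bundle on $Q$.

Let $\ka$ be an abelian variety with $\mathrm{End}(\ka)=\ZZ$ and $\dim\ka>4q$. Let $Y\subset Q\times\ka$ be a very general complete intersection of dimension $q$, cut out by sections of a high power of a very ample line bundle. Then $Y$ is normal and lies in $Q^\circ\times\ka$. Let $X_i$ be its preimage in $Q_i^\circ\times\ka$. By Bertini's theorems, $X_i$ is smooth and irreducible. By adjunction, $K_Y$ is ample and $X_i\to Y$ is a projective crepant resolution.

Let $\widetilde B$ be the preimage of $Y$ under the finite map $\PP(E)\times\ka\to Q\times\ka$ given by the point $o$. It is a smooth connected complete intersection of ample divisors, of dimension $q-d\geq d$. The group $\Gamma$ acts freely on it, and $B=\widetilde B/\Gamma$ is a subvariety of $Y$. By the Lefschetz theorem, the projection $\mathrm{pr}\colon\widetilde B\to\ka$ is an Albanese map. Hence
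\begin{equation}\label{eq:alb}
\text{every morphism $B\to\ka$ has the form $k\cdot\mathrm{pr}+a$, with $k\in\ZZ$ and $a\in\ka$.}
\end{equation}

\begin{lemma}\label{lem:general}
The projection $\mathrm{pr}\colon Y\to\ka$ is injective. If $k\cdot\mathrm{pr}(B)+a\subset\mathrm{pr}(Y)$ with $k\neq0$, then $k=1$ and $a=0$.
\end{lemma}

\begin{proof}
The variety $Y$ is cut out by $c=\dim Q+\dim\ka-q$ equations. Any four distinct points impose independent conditions on each equation. Pairs of distinct points with the same image in $\ka$ form a family of dimension $2\dim Q+\dim\ka<2c$. So a general $Y$ contains no such pair.

Now fix $k$, and consider quadruples of distinct points whose images $b_1,b_2,b_1',b_2'$ in $\ka$ satisfy $b_1'-kb_1=b_2'-kb_2$. They form a family of dimension at most $4\dim Q+3\dim\ka<4c$. So a very general $Y$ contains no such quadruple for any $k$. If $k\neq0$ and $(k,a)\neq(1,0)$, the map $b\mapsto kb+a$ is finite and has finitely many fixed points. If it sent $\mathrm{pr}(B)$ into $\mathrm{pr}(Y)$, two general points of $B$ would give such a quadruple.
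\end{proof}

Let $K=\CC(B)$, and let $T_1,T_2$ be the tori of Proposition \ref{prop:tori} for the extension $\CC(\widetilde B)/K$. Let $F_i$ be the fiber of $X_i\to Y$ over the generic point of $B$.

\begin{lemma}\label{lem:fiber}
The torus $T_i$ is a locally closed subvariety of $F_i$. It contains the generic point of every geometrically integral $K$-subvariety of $F_i$.
\end{lemma}

\begin{proof}
The $K$-scheme $F_i$ is the twist, by an $H$-torsor, of the fiber of $U_i\to U$ over $o$. By Hilbert's Theorem 90, this torsor is induced by the $\Gamma$-torsor $\CC(\widetilde B)/K$. The fiber over $o$ is the union of the torus orbits attached to the interior cones of $\Sigma_i$, and the Galois group permutes these orbits through $\Gamma$. By Theorem \ref{thm:toric}, exactly one orbit is stable, and its twist is $T_i$. For a geometrically integral subvariety, the orbit containing its geometric generic point must be stable.
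\end{proof}

\subsection{Comparing subvarieties}
We can now prove Theorem \ref{thm:intro}, in every dimension $q\geq6r$.

\begin{theorem}\label{thm:main}
The variety $X_2$ has a subvariety birational to $B\times\PP^r$, and $X_1$ has none. In particular, $X_1$ and $X_2$ are not piecewise isomorphic.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:fiber} and Proposition \ref{prop:tori}, the closure of $T_2$ in $X_2$ is birational to $B\times\PP^r$.

Suppose that $\phi\colon B\times\PP^r\dashrightarrow X_1$ is birational onto its image. Its composition with $X_1\to\ka$ is a morphism which is constant along $\PP^r$. By \eqref{eq:alb}, this composition is given by $k\cdot\mathrm{pr}+a$. The fibers of $X_1\to\ka$ have dimension less than $d\leq\dim B$, so $k\neq0$. Lemma \ref{lem:general} now shows that $(k,a)=(1,0)$, and that the composition of $\phi$ with $X_1\to Y$ is the projection onto $B\subset Y$.

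Over the generic point of $B$, the map $\phi$ therefore yields a $K$-rational subvariety of $F_1$ of dimension $r$. By Lemma \ref{lem:fiber}, its generic point lies in $T_1$. Since $\dim T_1=r$, the torus $T_1$ is $K$-rational, contrary to Proposition \ref{prop:tori}.

Finally, a piecewise isomorphism induces a bijection between scheme-theoretic points which preserves residue fields over $\CC$. So $X_1$ and $X_2$ are not piecewise isomorphic.
\end{proof}

The argument uses that $Y$ contains no rational curves, and it compares subvarieties rather than classes in the Grothendieck ring. Two related questions are therefore not decided here.

\begin{question}
Are birational Calabi--Yau manifolds piecewise isomorphic? Do the varieties $X_1$ and $X_2$ above have the same class in the Grothendieck ring before completion?
\end{question}

\end{document}
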